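\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{Wong-Zakai approximation of solutions to singular stochastic
partial differential equations with reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stochastic heat equation with multiplicative noise, reflected at
an arbitrary continuous obstacle. We prove that its renormalized Wong-Zakai
approximations converge uniformly, with the same counterterms as without
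reflection. For space-time white noise the limit is an It\^o solution. For
the nonlinear parabolic Anderson model in dimension two, where It\^o calculus
is not available, we obtain existence and uniqueness for the reflected
equation. Both results follow from a deterministic theorem which applies at
every subcritical regularity: the Skorohod problem is well posed, and its
solution depends continuously on the flow of the unreflected equation.
\end{abstract}

\section{Introduction}

By the theorem of Wong and Zakai~\cite{wz}, a stochastic differential equation
is the limit of the ordinary differential equations obtained by smoothing its
noise. With normal reflection in a Euclidean domain, such theorems were proved
by Doss and Priouret~\cite{dp} for smooth domains, and by Evans and
Stroock~\cite{es}, in law, for nonsmooth ones. Strong convergence in nonsmooth
domains is due to Aida and Sasaki~\cite{as} and Zhang~\cite{zhang}; see also
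\cite{aida2}. Aida and Sasaki also proposed a pathwise treatment of reflection
by rough paths. Existence was then obtained by Aida~\cite{aida3,aida4}, and
uniqueness on the half line by Deya, Gubinelli, Hofmanov\'a and
Tindel~\cite{dght}; see also \cite{rtt}. Gassiat~\cite{gassiat} showed that
uniqueness can fail in a half plane. Thus a general pathwise theory can be
expected only for a scalar unknown.

In this paper we develop such a theory in infinite dimensions. We consider the
equation
\begin{equation}\label{spde}
\partial_tu=\Delta u+b(u)+\sigma(u)\xi+\eta,\qquad
u\ge\ell,\quad \eta\ge0,\quad\int(u-\ell)\,d\eta=0
\end{equation}
on the $d$-dimensional torus, where $\xi$ is a noise, $\ell$ is an obstacle and
$\eta$ is the reflection measure. For $d=1$ and space-time white noise, it was
studied by Nualart and Pardoux~\cite{np} for constant $\sigma$. For general
$\sigma$, existence and uniqueness were proved through It\^o calculus by
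Donati-Martin and Pardoux~\cite{dmp} and Xu and Zhang~\cite{xz}. We refer to
\cite{zambotti} for an account. Without reflection, the Wong-Zakai theorem for
this equation is due to Hairer and Pardoux~\cite{hp}. It involves a divergent
counterterm and relies on regularity structures~\cite{hairer}. For $d=2$ and
spatial white noise, the unreflected equation was solved in \cite{hairer,gip}.
As far as we know, in the presence of reflection neither a Wong-Zakai theorem
in the first case nor a solution theory in the second has been obtained. The
difficulty is that near the contact set $\{u=\ell\}$ the solution loses the
local expansion which gives a meaning to $\sigma(u)\xi$.

We solve both problems. More generally, we show that convergence of the models
for the unreflected equation implies convergence of the reflected solutions,
however many terms the expansion has. We never expand the reflected solution.
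We use only short time estimates, in the supremum norm, for the unreflected
flow and its first three derivatives. The maximum principle turns them into
kernel estimates. These show that a nonnegative forcing which keeps the
solution bounded has only a small effect on the linearized equation. It follows
that the reflected solution is Lipschitz continuous in the obstacle, uniformly
in the regularization. Comparison with a splitting scheme then gives the
convergence. Our results are restricted to one scalar equation with one
obstacle, and the order of convergence that we obtain is not expected to be
optimal.

In Section 2, we formulate the Skorohod problem for a flow and state the
deterministic theorem (Theorem~\ref{det}) and the main theorem
(Theorem~\ref{main}). Section 3 contains the estimates for linearized
equations. We prove Theorem~\ref{det} in Section 4 and Theorem~\ref{main} in
Section 5.

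\section{Preliminary and main theorem}

Let $\TT=\RR^d/{\mathbb Z}^d$, $T>0$ and $Q=[0,T]\times\TT$. We write $|x-y|$
for the distance on $\TT$, $B(x,r)$ for the open ball, $P_t=e^{t\Delta}$ for
the heat semigroup and $p_t$ for its kernel. The symbol $\|\cdot\|$ denotes the
supremum norm and the associated operator norms. We put $u_t=u(t,\cdot)$ and
$B_M=\{v\in C(\TT)~|~\|v\|\le M\}$. Parabolic equations with continuous
coefficients are understood in the mild sense.

Fix $M>0$. Let $F$ be a smooth function on $Q\times\RR$ which vanishes for
$|u|\ge M$. Let $S_{s,t}v$ be the value at time $t$ of the solution to
\begin{equation}\label{free}
\partial_tu=\Delta u+F(t,x,u),\qquad u_s=v\in C(\TT).
\end{equation}
We call $S$ a smooth flow. The maps $S_{s,t}$ are smooth and order preserving,
and they leave $B_{M'}$ invariant for every $M'\ge M$. For $\ell\in C(Q)$ and
$v\ge\ell_0$, the corresponding reflected equation is
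\begin{equation}\label{refl}
\partial_tu=\Delta u+F(t,x,u)+\eta,\quad u_0=v,\quad u\ge\ell,\quad
\eta\ge0,\quad\int_Q(u-\ell)\,d\eta=0.
\end{equation}
By its solution we mean, as in \cite{np,dmp}, the limit of the penalized
equations. This construction is recalled in Lemma~\ref{smooth}.

\begin{defin}
Let $K\ge1$ and $0<\kappa\le1/2$. A smooth flow $S$ satisfies Condition (H) if
\begin{equation}\label{H}
\|D^k(S_{s,t}-P_{t-s})(v)\|\le K(t-s)^{\kappa},\qquad k=0,1,2,3,
\end{equation}
for all $v\in B_{M+1}$ and $0\le s\le t\le T$ with $t-s\le1/K$. Here $D$ is the
derivative in $v$. We denote by $\cS=\cS(M,K,\kappa)$ the closure of the set of
these flows with respect to the distance
\[
\rho(S,S')=\sup\{\|S_{s,t}v-S'_{s,t}v\|~|~0\le s\le t\le T,\ v\in B_M\}.
\]
\end{defin}

Condition (H) puts no bound on $F$ itself. An element of $\cS$ is an order
preserving flow of Lipschitz maps of $B_M$ and satisfies (\ref{H}) with $k=0$,
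but it need not be generated by a function $F$. We define reflection for such a
flow as follows.

\begin{defin}\label{skorohod}
Let $S\in\cS$ and $u\in C(Q)$ with $\|u\|\le M$. For a partition
$\pi=\{0=t_0<\dots<t_m=T\}$ with mesh $|\pi|$, set
\begin{equation}\label{etapi}
\eta^{\pi}(dt,dx)=\sum_{k=1}^m\delta_{t_k}(dt)\,
\bigl(u_{t_k}-S_{t_{k-1},t_k}u_{t_{k-1}}\bigr)(x)\,dx.
\end{equation}
The pair $(u,\eta)$ is a solution of the Skorohod problem for $(S,\ell,v)$ if
\begin{itemize}
\item[(i)] $u_0=v$ and $u\ge\ell$,
\item[(ii)] $u_t\ge S_{s,t}u_s$ for all $s\le t$,
\item[(iii)] $\eta^{\pi}$ converges weakly to the finite measure $\eta$ as
$|\pi|\to0$, and $\int_Q(u-\ell)\,d\eta=0$.
\end{itemize}
\end{defin}

Put $\omega_\ell(h)=\sup\{\|P_{t-s}\ell_s-\ell_t\|~|~0\le t-s\le h\}$. This
tends to $0$ with $h$.

\begin{thm}\label{det}
Let $S\in\cS$, $\ell\in C(Q)$, $\max\ell<M$, $v\in B_M$ and $v\ge\ell_0$.

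\noindent
$(1)$ The Skorohod problem for $(S,\ell,v)$ has a unique solution $(u,\eta)$.
The function $u=\Gamma(S,\ell,v)$ is the smallest one satisfying {\rm (i)} and
{\rm (ii)}. If $S$ is a smooth flow satisfying {\rm (H)}, then $(u,\eta)$ is
the solution of $(\ref{refl})$.

\noindent
$(2)$ There is a constant $C=C(d,T,M,K,\kappa)$ such that, for any second set
of data $(S',\ell',v')$ of the same kind and any $0<h\le1/K$,
\begin{equation}\label{stab}
\|\Gamma(S,\ell,v)-\Gamma(S',\ell',v')\|\le
C\Bigl(\|v-v'\|+\|\ell-\ell'\|+\frac{\rho(S,S')}{h}+h^{\kappa}
+\omega_\ell(h)\Bigr).
\end{equation}

\noindent
$(3)$ If $S^j\to S$ in $\cS$, then the reflection measures for $(S^j,\ell,v)$
converge weakly to $\eta$.
\end{thm}

In particular, $\Gamma$ is Lipschitz continuous in $(\ell,v)$. For $\ell=0$ it
is H\"older continuous in $S$ with exponent $\kappa/(1+\kappa)$.

We turn to the stochastic equation. Let $\sigma,b\in C_c^\infty(\RR)$ and
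$0<\alpha<1$. We use the regularity structure of \cite{hairer} for the equation
$\partial_tu=\Delta u+b(u)+\sigma(u)\xi$, in which the noise symbol $\Xi$ has
degree $\alpha-2$. For an admissible periodic model $Z$, the unreflected
equation is the fixed point problem
\begin{equation}\label{abstract}
U={\mathcal P}\bigl(1_{\{t>s\}}(\sigma(U)\Xi+b(U))\bigr)+P_{\cdot-s}v,
\end{equation}
where ${\mathcal P}$ is the abstract convolution with the heat kernel. We
denote the distance of models over a fixed large neighborhood of $Q$ by
$\|Z;Z'\|$.

\begin{defin}
Random admissible models $Z_\ep$ satisfy Condition (R) if the following hold.
\begin{itemize}
\item[(R1)] For all $s$ and $v$, the reconstruction of the solution to
(\ref{abstract}) for $Z_\ep$ solves (\ref{free}) with a smooth function
$F_\ep$. This function vanishes for $|u|\ge M_0$, where $M_0$ is nonrandom and
independent of $\ep$.
\item[(R2)] $Z_\ep$ converges in probability to a model $Z$ as $\ep\to0$.
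\end{itemize}
\end{defin}

Condition (R) concerns only the unreflected equation. It is known in the
following two cases, in which $\xi_\ep$ is the convolution of $\xi$ with a
smooth, even, compactly supported mollifier at (parabolic) scale $\ep$.
\begin{itemize}
\item[(W)] $d=1$ and $\xi$ is space-time white noise \cite{hp}. Here, for
constants $c_i$ depending on the mollifier,
\[
F_\ep=b+\sigma\xi_\ep-c_0\ep^{-1}\sigma'\sigma-c_1(\sigma')^3\sigma
-c_2\sigma''\sigma'\sigma^2.
\]
For fixed $s$ and $v$, the solution for the limit model is almost surely the
It\^o solution of the unreflected equation.
\item[(P)] $d=2$ and $\xi$ is spatial white noise
\cite[Sections 9 and 10.4]{hairer}. Here
$F_\ep=b+\sigma\xi_\ep-C_\ep\sigma'\sigma$, where $C_\ep$ diverges
logarithmically.
\end{itemize}
In both cases the cited papers also prove that
\begin{equation}\label{modelrate}
E\|Z_\ep;Z\|\le C\ep^{\delta}\qquad\mbox{for some }\delta>0.
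\end{equation}
We can now state our main theorem.

\begin{thm}\label{main}
Assume {\rm (R)}. Let $\ell\in C(Q)$, $v\in C(\TT)$ and $v\ge\ell_0$. Let
$(u_\ep,\eta_\ep)$ be the solution of $(\ref{refl})$ with $F=F_\ep$.

\noindent
$(1)$ Almost surely, the model $Z$ defines a flow $S$ which belongs to
$\cS(M,K,\kappa)$ for every $M\ge M_0$, with $\kappa$ nonrandom and
$K=K(M)$ random. Hence, outside a null set which does not depend on $(\ell,v)$,
the Skorohod problem for $(S,\ell,v)$ has a unique solution $(u,\eta)$. As
$\ep\to0$,
\[
\max_Q|u_\ep-u|\to0\quad\mbox{and}\quad\eta_\ep\to\eta\ \mbox{ weakly},
\qquad\mbox{in probability}.
\]

\noindent
$(2)$ In the cases {\rm (W)} and {\rm (P)}, suppose that $\ell$ is H\"older
continuous. Then there is $\theta>0$ such that
$\ep^{-\theta}\max_Q|u_\ep-u|\to0$ in probability, and almost surely along
$\ep=2^{-n}$.

\noindent
$(3)$ In the case {\rm (W)}, $u$ is adapted and $(u,\eta)$ solves
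$(\ref{spde})$ in the It\^o sense. That is, for every $\psi\in C^\infty(Q)$
with $\psi_T=0$, almost surely,
\begin{equation}\label{ito}
\int_{\TT}v\psi_0\,dx+\int_Q\bigl(u(\partial_t+\Delta)\psi+b(u)\psi\bigr)dt\,dx
+\int_Q\sigma(u)\psi\,\xi(dt,dx)+\int_Q\psi\,d\eta=0.
\end{equation}
\end{thm}

\begin{rem}
(1) The compact support of $\sigma$ and $b$ serves to exclude explosion. For
arbitrary smooth coefficients in (W) and (P), we multiply them by a cut-off
function. Since $F_\ep$ depends locally on $\sigma$ and $b$, the theorem then
applies as long as $\|u_t\|$ stays below the cut-off level.

\noindent
(2) No lower bound on $\alpha>0$ is used in the proof. For rougher Gaussian
noises, the convergence of models and the form of the renormalized equation are
given by \cite{bhz,ch,bcch} under the hypotheses of those papers. Counterterms
containing $\nabla u$ are excluded by (R1). They vanish for the BPHZ
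renormalization when the noise, the mollifier and the truncated heat kernel are
symmetric under the reflections $x_i\mapsto-x_i$.
\end{rem}

\section{Estimates for linearized equations}

In this section and the next, $C$ and $h_0\le1/K$ denote positive constants
which depend only on $d,T,M,K,\kappa$. We decrease $h_0$ whenever necessary.
These constants do not depend on the size of $F$. We put $\beta=\kappa/2$.

Let $X$ be the Brownian motion on $\TT$ with generator $\Delta$. Choose
$A=A(d)$ such that $P(|X_r-X_0|\ge A\sqrt h/2)\le1/8$ whenever $r\le h$. Set
\[
c=\frac{\log3}{8A},\qquad q_h(x)=h^{-d/2}e^{-c|x|/\sqrt h}.
\]
For $0<h\le1$ we have $p_h\le Cq_h$, $\|q_h\|_{L^1}\le C$ and
\begin{equation}\label{q}
q_{h'}\le Cq_h\quad(h/2\le h'\le h),\qquad
q_h*q_{h'}\le Cq_h\quad(h'\le h/2).
\end{equation}
The last inequality follows from $q_h(x-z)\le q_h(x)e^{c|z|/\sqrt h}$.

\begin{lem}\label{local}
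Let $0<h\le1$, $a>0$, and let $\Phi$ be a bounded operator on $C(\TT)$. Suppose
that, for all $x\in\TT$ and $R\ge0$, we have
$|\Phi f(x)|\le ae^{-2cR}\|f\|$ whenever $f$ vanishes on $B(x,R\sqrt h)$. Then
$|\Phi P_hf|\le Ca\,q_h*|f|$ for all $f\in C(\TT)$.
\end{lem}

\begin{proof}
Fix $x\ne y$, and put $R=|x-y|/\sqrt h$ and $g=p_h(\cdot-y)$. Take a continuous
function $0\le\chi\le1$ which equals $1$ on $B(x,R\sqrt h/2)$ and vanishes
outside $B(x,3R\sqrt h/4)$. The assumption gives
$|\Phi((1-\chi)g)(x)|\le Cah^{-d/2}e^{-cR}$. By the Gaussian decay of $p_h$, we
have $\|\chi g\|\le Ch^{-d/2}e^{-cR}$, and $\|\Phi\|\le a$. Hence
$|\Phi g(x)|\le Caq_h(x-y)$. It remains to integrate against $f(y)\,dy$.
\end{proof}

For a continuous function $V$ on $I\times\TT$, where $I$ is a compact interval,
let $U_{s,t}$ be the evolution operators of
$\partial_t\varphi=\Delta\varphi+V\varphi$. They are positive, by the
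Feynman-Kac formula
\[
U_{s,t}f(x)=E_x\Bigl[\exp\Bigl(\int_0^{t-s}V(t-r,X_r)\,dr\Bigr)f(X_{t-s})\Bigr].
\]
The first part of the next lemma uses the method of successive exit times,
which is familiar from the theory of heat kernels.

\begin{lem}\label{linear}
Suppose that $\|U_{s,t}-P_{t-s}\|\le K(t-s)^\kappa$ for all $s\le t$ in $I$
with $t-s\le1/K$. Then, for $h=t-s\le h_0$,
\begin{align}
|U_{s,t}f(x)|&\le Ce^{-8cR}\|f\|\quad\mbox{if $f$ vanishes on $B(x,R\sqrt h)$},
\label{decay}\\
|U_{s,t}f-P_hf|&\le Ch^{\beta}\,q_h*|f|.\label{kernel}
\end{align}
\end{lem}

\begin{proof}
Let $Kh_0^\kappa\le1/8$. The assumption bounds the total variation distance of
the kernels, so it applies to bounded Borel functions. Let
$G=\TT\setminus B(x,A\sqrt h/2)$. For $s\le t'\le t$ we have
\[
U_{s,t'}1_G(x)\le\frac14,\qquad
U_{s,t'}1_G(z)\ge\frac34\quad\mbox{if }|z-x|=A\sqrt h.
\]
Let $\tau$ be the first time at which $|X-X_0|=A\sqrt h$. The strong Markov
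property gives
\[
E_x\Bigl[\exp\Bigl(\int_0^\tau V(t'-r,X_r)\,dr\Bigr);\ \tau\le t'-s\Bigr]
\le\frac13
\]
for every $x$ and $t'\in[s,t]$. In order to leave $B(x,R\sqrt h)$, the path
must make $\lfloor R/A\rfloor$ successive displacements of size $A\sqrt h$.
Therefore $|U_{s,t}f(x)|\le\frac98\,3^{-\lfloor R/A\rfloor}\|f\|$, which is
(\ref{decay}).

The estimate (\ref{decay}) also holds for $P_h$. Taking the geometric mean with
the assumption, we see that $\Phi=U_{s,t}-P_h$ satisfies the hypothesis of
Lemma~\ref{local} with $a=Ch^\beta$. Thus
\begin{equation}\label{onestep}
|(U_{s,t}-P_h)P_hf|\le Ch^\beta q_h*|f|.
\end{equation}
Let $N$ be the smallest constant such that $U_{s,t}f\le Nq_{t-s}*f$ for all
$f\ge0$ and $0<t-s\le h_0$. It is finite because $V$ is bounded. Put
$h_k=2^{-k}h$ and $r_k=s+h_k$. Since $U_{r_k,t}P_{h_k}f\to U_{s,t}f$,
\[
U_{s,t}f-P_hf=\sum_{k\ge0}U_{r_k,t}
\bigl(U_{r_{k+1},r_k}-P_{h_{k+1}}\bigr)P_{h_{k+1}}f.
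\]
Here $U_{r_0,t}$ is the identity, and $h/2\le t-r_k\le h$ for $k\ge1$. By
(\ref{onestep}) and (\ref{q}),
\[
|U_{s,t}f-P_hf|\le C(1+N)\sum_{k\ge0}h_{k+1}^\beta\,q_h*|f|
\le C(1+N)h^\beta q_h*|f|.
\]
This implies $N\le C+C(1+N)h_0^\beta$. Hence $N\le C$ if $h_0$ is small, and
(\ref{kernel}) follows.
\end{proof}

For the rest of this section, $S$ is a smooth flow satisfying (H).

\begin{lem}\label{second}
For $v\in B_M$ and $h=t-s\le h_0$,
\begin{align}
|DS_{s,t}(v)f-P_hf|&\le Ch^\beta\,q_h*|f|,\label{D1}\\
|D^2S_{s,t}(v)[f,g]|&\le Ch^\beta\|g\|\,q_h*|f|.\label{D2}
\end{align}
\end{lem}

\begin{proof}
Let $v\in B_{M+1}$ and $V(r,x)=\partial_uF(r,x,S_{s,r}v(x))$. The evolution
operator for $V$ on $[s',t']\subset[s,t]$ is $DS_{s',t'}(S_{s,s'}v)$. Hence
Lemma~\ref{linear} applies. This proves (\ref{D1}), and also (\ref{decay}) and
(\ref{onestep}) for $DS_{s,t}(v)$.

Now let $v\in B_M$ and $\|g\|\le1$. Suppose that $f$ vanishes on
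$B(x,R\sqrt h)$, and consider $\zeta(\lambda)=DS_{s,t}(v+\lambda g)f(x)$ for
$|\lambda|\le1$. We have $|\zeta|\le Ce^{-8cR}\|f\|$ by (\ref{decay}), and
$|\zeta''|\le K\|f\|$ by (H). Taylor's formula at $\lambda=e^{-4cR}$ gives
$|\zeta'(0)|\le Ce^{-4cR}\|f\|$. Also $|\zeta'(0)|\le Kh^\kappa\|f\|$ by (H).
So Lemma~\ref{local} applies to $\Phi=D^2S_{s,t}(v)[\,\cdot\,,g]$ with
$a=Ch^\beta$, and
\begin{equation}\label{onestep2}
|D^2S_{s,t}(v)[P_hf,g]|\le Ch^\beta\|g\|\,q_h*|f|.
\end{equation}

Let $N'$ be the smallest constant such that
$|D^2S_{s,t}(v)[f,g]|\le N'\|g\|\,q_{t-s}*|f|$ for all $v\in B_M$, all $f,g$
and $0<t-s\le h_0$. It is finite by Duhamel's formula, because $\partial_uF$
and $\partial_u^2F$ are bounded. With $h_k$ and $r_k$ as before, put
\[
v_k=S_{s,r_k}v,\qquad g_k=DS_{s,r_k}(v)g,\qquad
a_k=D^2S_{r_k,t}(v_k)[P_{h_k}f,g_k].
\]
Then $v_k\in B_M$, $\|g_k\|\le2\|g\|$, $a_0=0$ and
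$a_k\to D^2S_{s,t}(v)[f,g]$. Writing $\Psi=S_{r_{k+1},r_k}$, we obtain from the
chain rule
\begin{align*}
a_{k+1}-a_k&=D^2S_{r_k,t}(v_k)
\bigl[(D\Psi(v_{k+1})-P_{h_{k+1}})P_{h_{k+1}}f,\ g_k\bigr]\\
&\quad+DS_{r_k,t}(v_k)\,D^2\Psi(v_{k+1})[P_{h_{k+1}}f,\ g_{k+1}].
\end{align*}
We estimate the first term by (\ref{onestep}) and the definition of $N'$, and
the second by (\ref{onestep2}) and (\ref{D1}). Using (\ref{q}) and summing over
$k$, we get
\[
|D^2S_{s,t}(v)[f,g]|\le C(1+N')h^\beta\|g\|\,q_h*|f|.
\]
Hence $N'\le C$ for small $h_0$, and (\ref{D2}) follows.
\end{proof}

The next lemma is the main step. No bound on the forcing $\eta$ is assumed in
it.

\begin{lem}\label{key}
Let $\eta\ge0$ be continuous on $I\times\TT$, where $I\subset[0,T]$ is a compact
interval. Let $u$ solve $\partial_tu=\Delta u+F(t,x,u)+\eta$ with
$\|u\|\le M$. Let $U_{s,t}$ be the evolution operators for
$V=\partial_uF(t,x,u(t,x))$. Then, for $h=t-s\le h_0$,
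\begin{gather}
\|U_{s,t}-P_h\|\le Ch^\beta,\qquad
U_{s,t}f\le Cq_h*f\quad(f\ge0),\label{keyest}\\
\Bigl\|u_t-S_{s,t}u_s-\int_s^tP_{t-r}\eta_r\,dr\Bigr\|_{L^1}
\le Ch^\beta\int_s^t\|\eta_r\|_{L^1}\,dr.\label{L1}
\end{gather}
\end{lem}

\begin{proof}
Let $\varphi_r=U_{s,r}f$. We have the nonlinear variation of constants formula
of Alekseev~\cite{alekseev} and its linearization:
\begin{align}
u_t&=S_{s,t}u_s+\int_s^tDS_{r,t}(u_r)\eta_r\,dr,\label{ag1}\\
\varphi_t&=DS_{s,t}(u_s)f+\int_s^tD^2S_{r,t}(u_r)[\eta_r,\varphi_r]\,dr.
\label{ag2}
\end{align}
Indeed, for fixed $F$ and $\eta$, as $\delta\downarrow0$,
\[
u_{r+\delta}-S_{r,r+\delta}u_r=\delta\eta_r+o(\delta),\qquad
\varphi_{r+\delta}-DS_{r,r+\delta}(u_r)\varphi_r=O(\delta^2)
\]
in $C(\TT)$. So the integrands, which are continuous in $r$, are the right
derivatives of the continuous functions $S_{r,t}u_r$ and
$DS_{r,t}(u_r)\varphi_r$. The estimate (\ref{L1}) follows from (\ref{ag1}) and
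(\ref{D1}).

Next we bound the local mass of $\eta$. For $j\ge1$, let $h_j=2^{-j}h$ and
$I_j=[t-2h_j,t-h_j]$. Let $r\in I_j$. The kernel of $DS_{r,t}(u_r)$ is
nonnegative. By (\ref{D1}) and the lower bound for $p_{t-r}$, it is at least
$C^{-1}h_j^{-d/2}$ on $\{|x-y|<\sqrt{h_j}\}$, provided $h_0$ is small. The
integral in (\ref{ag1}) is at most $2M$, and its integrand is nonnegative.
Therefore
\[
\int_{I_j}\int_{B(x,\sqrt{h_j})}\eta(r,y)\,dy\,dr\le Ch_j^{d/2}
\qquad\mbox{for all }x\in\TT.
\]
For $r\in I_j$ we have
$q_{t-r}\le Ch_j^{-d/2}\,q_{2h_j}*1_{B(0,\sqrt{h_j})}$. Hence
$\int_{I_j}q_{t-r}*\eta_r\,dr\le C$ on $\TT$, and
\begin{equation}\label{kato}
\int_s^t(t-r)^\beta\,q_{t-r}*\eta_r\,dr\le C\sum_{j\ge1}h_j^\beta\le Ch^\beta.
\end{equation}
By (\ref{ag2}), (\ref{D2}), (\ref{kato}) and (H),
\[
\|\varphi_t-P_hf\|\le Kh^\kappa\|f\|+Ch^\beta\max_{s\le r\le t}\|\varphi_r\|.
\]
This holds for every $t\le s+h_0$. For small $h_0$ it gives
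$\max_r\|\varphi_r\|\le2\|f\|$, and then the first estimate in (\ref{keyest}).
The second one follows from the first by Lemma~\ref{linear}, applied with the
exponent $\beta$ in place of $\kappa$.
\end{proof}

\section{Skorohod problem for flows}

We first consider a smooth flow $S$ satisfying (H). Let $\ell\in C(Q)$ with
$\ell\le M$. The penalized equation is
\begin{equation}\label{pen}
\partial_tu^n=\Delta u^n+F(t,x,u^n)+\eta^n,\qquad
\eta^n=n\bigl((\ell-u^n)^+\bigr)^2.
\end{equation}
By comparison with the constants $\pm M$, its solutions starting in $B_M$
remain in $B_M$.

\begin{lem}\label{smooth}
Let $v\in B_M$. The solutions of $(\ref{pen})$ with $u^n_s=v\vee\ell_s$
converge uniformly on $[s,T]\times\TT$. Denote the limit at time $t$ by
$R^\ell_{s,t}v$.

\noindent
$(1)$ $R^\ell$ is an order preserving flow on $B_M$, and
$R^\ell_{s,t}v\ge\ell_t\vee S_{s,t}v$. For $v'\in B_M$, $\ell'\le M$ and
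$p=1,\infty$,
\begin{align}
\|(R^\ell_{s,t}v'-R^\ell_{s,t}v)^+\|_{L^p}&\le C\|(v'-v)^+\|_{L^p},
\label{lipv}\\
\|R^{\ell'}_{s,t}v-R^\ell_{s,t}v\|&\le C\|\ell'-\ell\|.\label{lipl}
\end{align}

\noindent
$(2)$ Let $s=0$, $v\ge\ell_0$ and $u_t=R^\ell_{0,t}v$. Then $\eta^n$ converges
weakly to a measure $\eta$, and $(u,\eta)$ satisfies $(\ref{refl})$ in the
sense of distributions. For $|\pi|\le h_0$ and every Lipschitz function $\psi$
on $Q$,
\begin{equation}\label{meas}
\eta(Q)\le C,\qquad
\Bigl|\int\psi\,d\eta^\pi-\int\psi\,d\eta\Bigr|
\le C|\pi|^\beta\bigl(\|\psi\|+{\rm Lip}(\psi)\bigr).
\end{equation}
In particular, $(u,\eta)$ solves the Skorohod problem for $(S,\ell,v)$.
\end{lem}

\begin{proof}
(1) Fix $n$. For $0\le\lambda\le1$, consider the solution $u^n$ of (\ref{pen})
with initial value $v+\lambda(v'-v)$ at time $s$ and obstacle
$\ell^\lambda=\ell+\lambda(\ell'-\ell)$. Its derivative $y$ in $\lambda$ solves
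\[
\partial_ty=\Delta y+(V-k)y+k(\ell'-\ell),\qquad y_s=v'-v,
\]
where $V=\partial_uF(t,x,u^n)$ and $k=2n(\ell^\lambda-u^n)^+\ge0$. Let $U$ and
$\tilde U$ be the evolution operators for $V$ and $V-k$, so that
$0\le\tilde U\le U$. Lemma~\ref{key} applies to $u^n$. Hence
$\varphi_t=U_{s,t}1$ satisfies $1/2\le\varphi_t\le2$ for $t-s\le h_0$. Since
\[
\varphi_t=\tilde U_{s,t}1+\int_s^t\tilde U_{r,t}(k_r\varphi_r)\,dr,
\]
we have $\int_s^t\tilde U_{r,t}k_r\,dr\le4$. By Duhamel's formula and
(\ref{keyest}),
\[
|y_t|\le Cq_{t-s}*|v'-v|+4\|\ell'-\ell\|\qquad(t-s\le h_0).
\]
We integrate in $\lambda$ and iterate over intervals of length $h_0$. This
shows that, uniformly in $n$, the penalized solution is Lipschitz continuous in
$(v,\ell)$ for the supremum norm, and in $v$ for the $L^1$ norm.

Suppose that $\ell$ is smooth and $u^n_s\ge\ell_s$. Put
$a=\|F\|+\|(\partial_t-\Delta)\ell\|$. Then $\ell-\sqrt{a/n}$ is a subsolution
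of (\ref{pen}), and so $u^n\ge\ell-\sqrt{a/n}$ and $\eta^n\le a$. Thus the
functions $u^n$ are equicontinuous. They increase with $n$, so they converge
uniformly to a function which is at least $\ell$. A continuous obstacle is a
uniform limit from below of smooth ones, and the Lipschitz estimate extends the
conclusion to it.

The flow property, the monotonicity, the inequality
$R^\ell_{s,t}v\ge S_{s,t}v$ and the Lipschitz estimates pass to the limit. To
obtain (\ref{lipv}), use $R^\ell_{s,t}v'\le R^\ell_{s,t}(v\vee v')$.

(2) By (\ref{L1}), $\int_s^t\|\eta^n_r\|_{L^1}dr\le4M$ for $t-s\le h_0$. Hence
$\eta^n(Q)\le C$. Define $\eta^{n,\pi}$ by (\ref{etapi}) with $u^n$ in place of
$u$. We apply (\ref{L1}) on each interval of $\pi$ and use
\[
\|P_{t_k-r}\psi_{t_k}-\psi_r\|\le C|\pi|^{1/2}{\rm Lip}(\psi)
\qquad(t_{k-1}\le r\le t_k).
\]
This gives (\ref{meas}) for $\eta^n$ and $\eta^{n,\pi}$. For fixed $\pi$,
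$\eta^{n,\pi}$ converges to $\eta^\pi$ in total variation. Therefore $\eta^n$
converges weakly, and its limit $\eta$ satisfies (\ref{meas}). Finally,
$u\ge\ell$ and
$\int(u-\ell)\,d\eta=\lim_n\int(u^n-\ell)\,d\eta^n\le0$.
\end{proof}

We record a consequence of (\ref{lipv}). Let $0=t_0<\dots<t_m=t$ and
$w_0,\dots,w_m\in B_M$. For $p=1,\infty$,
\begin{equation}\label{tele}
\|(w_m-R^\ell_{0,t}w_0)^+\|_{L^p}\le
C\sum_{k=1}^m\|(w_k-R^\ell_{t_{k-1},t_k}w_{k-1})^+\|_{L^p}.
\end{equation}
To see this, put $y_k=R^\ell_{t_k,t}w_k$. Then $y_m\ge w_m$, and we estimate
each $(y_k-y_{k-1})^+$ by the flow property and (\ref{lipv}).

Next we introduce a splitting scheme. It plays the role of the Euler-Peano
approximation in \cite{as}. For $S\in\cS$, $v\ge\ell_0$ and a partition $\pi$,
define $w^\pi$ by $w^\pi_0=v$ and
\[
w^\pi_t=S_{t_{k-1},t}w^\pi_{t_{k-1}}\quad(t_{k-1}\le t<t_k),\qquad
w^\pi_{t_k}=\ell_{t_k}\vee S_{t_{k-1},t_k}w^\pi_{t_{k-1}}.
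\]

\begin{lem}\label{split}
Let $S$ be a smooth flow satisfying {\rm (H)}. If $|\pi|\le h\le1/K$, then
\begin{equation}\label{spliterr}
0\le R^\ell_{0,t}v-w^\pi_t\le C(h^\kappa+\omega_\ell(h))
\qquad(0\le t\le T).
\end{equation}
\end{lem}

\begin{proof}
The first inequality follows by induction from
$R^\ell_{s,t}v\ge\ell_t\vee S_{s,t}v$. Put $\delta=Kh^\kappa+\omega_\ell(h)$.
For $t_{k-1}\le t<t_k$, Condition (H) gives
\[
w^\pi_t\ge P_{t-t_{k-1}}\ell_{t_{k-1}}-Kh^\kappa\ge\ell_t-\delta.
\]
So between the partition points, $w^\pi$ solves (\ref{pen}) with the obstacle
$\ell-\delta$, for every $n$. Its jumps are upward. By comparison,
$w^\pi_t\ge R^{\ell-\delta}_{0,t}v$. We conclude by (\ref{lipl}).
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{det}$]
\emph{Stability for smooth flows.} Let $S$ and $S'$ be smooth flows satisfying
(H), with reflected flows $R$ and $R'$. Fix $t$, and take a partition of
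$[0,t]$ with mesh at most $h$ and at most $T/h+1$ intervals. Let $w_k$ be the
value at $t_k$ of the splitting scheme for $S'$. Then
\[
w_k\le\ell_{t_k}\vee S_{t_{k-1},t_k}w_{k-1}+\rho(S,S')
\le R^\ell_{t_{k-1},t_k}w_{k-1}+\rho(S,S').
\]
By (\ref{tele}) with $p=\infty$, and Lemma~\ref{split} for $S'$,
\[
R'^{\,\ell}_{0,t}v\le R^\ell_{0,t}v+
C\bigl(\rho(S,S')/h+h^\kappa+\omega_\ell(h)\bigr).
\]
We exchange $S$ and $S'$, and then use (\ref{lipv}) and (\ref{lipl}). This
proves (\ref{stab}) for the solutions constructed in Lemma~\ref{smooth}.

\emph{Existence.} Let $S\in\cS$. Take smooth flows $S^j$ satisfying (H) such
that $\rho_j=\rho(S^j,S)\to0$. Let $R^{j,\ell}$ be their reflected flows and
$(u^j,\eta^j)$ their solutions. By (\ref{stab}), in which $h$ is arbitrary,
$u^j$ converges uniformly to a function $u$. This function satisfies (i) and
(ii). For fixed $\pi$, the measures $\eta^{j,\pi}$ formed from $(S^j,u^j)$
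converge to $\eta^\pi$. By (\ref{meas}), $\eta^j$ converges weakly to a measure
$\eta$ which again satisfies (\ref{meas}). Also
$\int(u-\ell)\,d\eta=\lim_j\int(u^j-\ell)\,d\eta^j=0$. Hence $(u,\eta)$ is a
solution. The estimates (\ref{stab}) and (\ref{spliterr}) pass to the limit.
Since (\ref{stab}) and (\ref{meas}) now hold on all of $\cS$, the same argument
proves (3) for the solutions just constructed.

\emph{Minimality.} Let $w$ satisfy (i) and (ii). Since $S$ is order preserving,
$w\ge w^\pi$ for every $\pi$. By (\ref{spliterr}), $w\ge u$.

\emph{Uniqueness.} Let $(w,\nu)$ be any solution. It remains to show that
$w\le u$. Fix $t$ and $\delta>0$ with $\ell+\delta\le M$. Let $\pi$ be a
partition with $m$ intervals which contains $t$. Put
$\mu_k=w_{t_k}-S_{t_{k-1},t_k}w_{t_{k-1}}\ge0$, and let $\nu^\pi$ be the
measure (\ref{etapi}) formed from $w$. We distinguish the points where
$w_{t_k}\le\ell_{t_k}+\delta$ from the others, and obtain
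\begin{align*}
w_{t_k}&\le(\ell_{t_k}+\delta)\vee S^j_{t_{k-1},t_k}w_{t_{k-1}}
+\rho_j+\delta^{-1}(w_{t_k}-\ell_{t_k})\mu_k\\
&\le R^{j,\ell+\delta}_{t_{k-1},t_k}w_{t_{k-1}}
+\rho_j+\delta^{-1}(w_{t_k}-\ell_{t_k})\mu_k.
\end{align*}
By (\ref{tele}) with $p=1$, and by (\ref{lipl}),
\[
\|(w_t-u^j_t)^+\|_{L^1}\le
C\Bigl(\delta+m\rho_j+\delta^{-1}\int_Q(w-\ell)\,d\nu^\pi\Bigr).
\]
We let $j\to\infty$, then $|\pi|\to0$, and finally $\delta\to0$. The integral
tends to $0$ by (iii). Hence $w_t\le u_t$. Thus $w=u$, and $\nu=\eta$ by (iii).
\end{proof}

\section{Proof of main theorem}

We use the local solution theory of regularity structures in the following
form. The unknown is allowed to be vector valued, while the noise, and hence
the model, is unchanged.

\begin{pro}[{\cite[Sections 6 and 7]{hairer}}]\label{rs}
There is $\kappa\in(0,1/2]$, depending only on $\alpha$, with the following
property. Let $m\ge1$ and $M,L>0$, and let $\sigma$ and $b$ range over a bounded
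subset of $C^\infty(\RR^m,\RR^m)$. Then there is $K\ge1$ such that, for every
admissible model $Z$ of norm at most $L$, every $s\in[0,T]$ and every
$v\in C(\TT,\RR^m)$ with $\|v\|\le M$, the equation $(\ref{abstract})$ has a
unique solution on $[s,s+1/K]$. Its reconstruction $u$ satisfies
\begin{equation}\label{rs1}
\|u_t-P_{t-s}v\|\le K(t-s)^\kappa.
\end{equation}
If $u'$ corresponds to a second such model $Z'$, then
$\|u_t-u'_t\|\le K\|Z;Z'\|$.
\end{pro}

For the reader's convenience, we indicate how this is read off from
\cite{hairer}. The equation is solved in the space $\cD^{\gamma,0}$ of singular
modelled distributions, with $\gamma$ slightly larger than $2-\alpha$. This is
also the space used in \cite{hp}. The bounds on the derivatives of $p_t$ show
that $P_{\cdot-s}v$ belongs to it, with norm at most a constant times $\|v\|$.
The map $U\mapsto\sigma(U)\Xi+b(U)$ is locally Lipschitz from $\cD^{\gamma,0}$
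to $\cD^{\gamma+\alpha-2,\alpha-2}$, by Propositions 6.12 and 6.13 there. Since
$\alpha-2>-2$, Theorem 7.1 and Lemma 7.3 there show that ${\mathcal P}$ maps the
latter space back to $\cD^{\gamma,0}$, with norm $O(h^\kappa)$ on an interval
of length $h$. This gives the fixed point and its Lipschitz dependence on the
model, as in Theorem 7.8 there. The reconstruction of $U$ is its coefficient of
$\mathbf 1$, which is bounded by the norm of $U$. Thus (\ref{rs1}) is the bound
on the first term of the right hand side of (\ref{abstract}).

\begin{lem}\label{verify}
Let $M\ge M_0$ and $L>0$. There is $K$ such that, if $Z_\ep$ satisfies
{\rm (R1)} and has norm at most $L$, then the flow $S^\ep$ of $F_\ep$ satisfies
{\rm (H)}. For two such models,
$\rho(S^\ep,S^{\ep'})\le K\|Z_\ep;Z_{\ep'}\|$.
\end{lem}

\begin{proof}
The case $k=0$ of (\ref{H}) is (\ref{rs1}). To treat the derivatives, we
consider difference quotients. For a smooth map $G:\RR^m\to\RR^m$ and
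$0<\lambda\le1$, put
\[
G_\lambda(y,z)=\Bigl(G(y),\ \frac{G(y+\lambda z)-G(y)}{\lambda}\Bigr)
=\Bigl(G(y),\ \int_0^1DG(y+r\lambda z)z\,dr\Bigr).
\]
If $G$ ranges over a bounded subset of $C^\infty$, so does $G_\lambda$,
uniformly in $\lambda$. Let $U$ and $U'$ solve (\ref{abstract}) with initial
values $v$ and $v+\lambda f$. The composition of smooth functions with modelled
distributions commutes with linear changes of variables. Hence
$(U,(U'-U)/\lambda)$ solves (\ref{abstract}) with the coefficients
$\sigma_\lambda,b_\lambda$ and the initial value $(v,f)$.

Let $v\in B_{M+1}$ and $f_1,f_2,f_3\in B_1$. We apply this construction three
times, in the directions $f_1$, $(f_2,0)$ and $(f_3,0,0,0)$. We obtain a system
with values in $\RR^8$, with uniformly bounded coefficients and with initial
value
\[
(v,f_1,f_2,0,f_3,0,0,0).
\]
By (R1) and the linearity of the reconstruction, the components of its
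reconstructed solution are the difference quotients of $S^\ep_{s,t}$ at $v$ of
order at most three in the directions $f_i$. The components of the heat flow of
the initial value are the same difference quotients of $P_{t-s}$. We apply
(\ref{rs1}) to this system and let $\lambda\to0$. Since $S^\ep_{s,t}$ is
smooth, this proves (H).

The estimate on $\rho$ holds on short intervals by Proposition~\ref{rs}. The
flows preserve $B_M$ and are uniformly Lipschitz on it, by (H). So the estimate
extends to $[0,T]$ by composition, after increasing $K$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$]
(1) Take a sequence $\ep_j\to0$ such that $Z_{\ep_j}\to Z$ almost surely, and
work on this event. Let $M\ge M_0$, and let $L$ be the norm of $Z$ plus one. By
Lemma~\ref{verify}, the flows $S^{\ep_j}$ with large $j$ form a Cauchy sequence
in $\cS(M,K,\kappa)$, where $K$ depends on $M$ and $L$. By
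Proposition~\ref{rs}, the limit $S$ is the flow of the unreflected equation for
the model $Z$. Since $M$ is arbitrary, Theorem~\ref{det} gives existence, and
uniqueness among all continuous $u$, for all $(\ell,v)$ simultaneously.

Fix $M\ge M_0$ with $M>\|v\|+\|\ell\|$. On the event $\|Z_\ep;Z\|\le1$, we have
$S^\ep\in\cS(M,K,\kappa)$ and $\rho(S^\ep,S)\le K\|Z_\ep;Z\|$. Hence
(\ref{stab}) gives
\begin{equation}\label{final}
\|u_\ep-u\|\le C\bigl(h^{-1}\|Z_\ep;Z\|+h^\kappa+\omega_\ell(h)\bigr)
\qquad(0<h\le1/K).
\end{equation}
Here $C$ and $K$ are almost surely finite and do not depend on $\ep$ or $h$. By
(R2), $u_\ep\to u$ in probability. The convergence of $\eta_\ep$ follows from
Theorem~\ref{det} (3), by passing to subsequences along which the models
converge almost surely.

(2) If $\ell$ is H\"older continuous, then $\omega_\ell(h)=O(h^{\kappa'})$ for
some $0<\kappa'\le\kappa$. By (\ref{modelrate}),
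$\ep^{-\delta/2}\|Z_\ep;Z\|\to0$ in probability, and almost surely along
$\ep=2^{-n}$. We take $h=\ep^{\delta/4}$ in (\ref{final}). This proves the
assertion for every $\theta<\kappa'\delta/4$.

(3) Let $({\mathcal F}_t)$ be the augmented filtration of $\xi$. For
deterministic $f\in B_M$, the process $t\mapsto S_{s,t}f$ is the It\^o solution
starting from $f$ at time $s$, by \cite{hp}. The flow is continuous in $f$, and
the It\^o solution is continuous in probability in $f$. So the same holds for
every ${\mathcal F}_s$-measurable $f$ with values in $B_M$. Therefore the
splitting schemes $w^\pi$ are adapted, and so is their limit $u$.

For a partition $\pi$, define the adapted process
$\bar u^\pi_t=S_{t_{k-1},t}u_{t_{k-1}}$ for $t_{k-1}\le t<t_k$. It is an It\^o
solution of the unreflected equation on each of these intervals, and its jumps
are given by $\eta^\pi$. Summing the weak formulations over the intervals, we
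obtain (\ref{ito}) with $(\bar u^\pi,\eta^\pi)$ in place of $(u,\eta)$.

Let $|\pi|\to0$. By (\ref{H}) with $k=0$ and the uniform continuity of $u$, we
have $\bar u^\pi\to u$ uniformly, almost surely. Since $\sigma$ is bounded and
continuous, the stochastic integrals converge in $L^2$. Also $\eta^\pi\to\eta$
weakly, by (iii). This proves (\ref{ito}). The remaining conditions in
(\ref{spde}) are contained in Definition~\ref{skorohod}.
\end{proof}

\end{document}
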